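\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Spreading of directions in right triangles]{Logarithmic Spreading of Directions for the Billiard Flow in Right Triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the billiard flow in a right triangle, or equivalently two elastic point masses on a segment. Up to reflections, the direction at time $t$ differs from the initial one by an integer multiple $n_t$ of twice an acute angle. We show that $n_t$ has exact order $\log t$: the ratio $n_t/\log t$ is tight and, on average over time, it stays away from zero with definite probability. No Diophantine condition is needed. This determines the rate of the very slow spreading of velocities seen in numerical experiments.
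\end{abstract}

\maketitle

\section{Introduction}

Let $0<\alpha<\pi/2$ and let $P_\alpha$ be a triangle of area $1/2$ with a horizontal leg, a vertical leg, and hypotenuse in the direction $e^{i\alpha}$. The unit speed billiard flow in $P_\alpha$ preserves the Liouville probability measure $\mu$.

Modulo $\pi$, a reflection in a leg changes the direction $\theta$ into $-\theta$, and a reflection in the hypotenuse changes it into $2\alpha-\theta$. The direction at time $t$ is therefore
\begin{equation}\label{direction}
\theta_t\equiv\pm(\theta_0-2n_t\alpha)\pmod\pi,\qquad n_t=\sum_k(-1)^{k-1}\chi_k .
\end{equation}
The sum runs over the reflections up to time $t$, and $\chi_k$ is $1$ or $0$ according to whether the $k$-th one is in the hypotenuse or not. We call $n_t$ the \emph{index} of the orbit. When $\alpha/\pi$ is irrational, the orbit can explore the circle of directions only through the growth of its index. Our subject is the rate of this growth.

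\begin{thm}\label{main}
Let $\alpha/\pi$ be irrational. There exist $c,C>0$ such that for every $t\geq C$,
\begin{equation}\label{upper}
\mu\{|n_s|>R\log t\}\leq CR^{-1/3}\qquad\text{for all }0\leq s\leq t,\ R\geq1,
\end{equation}
and
\begin{equation}\label{lower}
\frac1t\int_0^t\mu\{|n_s|>c\log t\}\,ds\geq c .
\end{equation}
\end{thm}

\begin{cor}\label{cor}
Let $\alpha/\pi$ be irrational and let $t$ be large.
\begin{enumerate}
\item For each $0<p<1/3$, the average $\frac1t\int_0^t\int|n_s|^p\,d\mu\,ds$ lies between two positive constant multiples of $(\log t)^p$.
\item For $0<\eps<1$, outside a set of measure $\eps$, an orbit spends all but a fraction $\eps$ of $[0,t]$ in at most $C\eps^{-6}\log t$ directions.
\item On a set of measure at least $c$, an orbit takes at least $c\log t$ directions before time $t$.
\end{enumerate}
\end{cor}

We first recall where the problem comes from, and then state a version of Theorem \ref{main} which is uniform in the angle.

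\subsection{Two masses on a segment}

Two point masses $m_1,m_2$ which collide elastically with each other and with the ends of a segment form the billiard in $P_\alpha$ with $\tan\alpha=\sqrt{m_2/m_1}$. The direction records the two velocities, hence the way the energy is shared.

This system has long been studied numerically; see \cite{ACG} and the account in \cite{WCP}. Wang, Casati and Prosen \cite{WCP} observed an apparently logarithmic growth of the number of velocities. They also found the distribution of the index so narrow that they proposed it remains localized for all time. Huang and Zhao \cite{HZ} observed the same logarithmic growth over $10^{10}$ collisions. Their preprint further asserts that almost every orbit takes only finitely many directions. By \eqref{lower}, neither form of localization occurs.

On the rigorous side, Gutkin and Troubetzkoy \cite{GT} proved that the index is recurrent, and the escaping orbits were studied in \cite{ST} and \cite{Tr}. Ergodicity was obtained for topologically generic polygons by Kerckhoff, Masur and Smillie \cite{KMS}, and for very well approximable angles by Vorobets \cite{V}. Two recent preprints \cite{O1,O2} announce ergodicity and weak mixing for every triangle with an irrational angle. These statements do not give the order of magnitude of $n_t$, and we will not use them. A logarithmic normalization is classical for Birkhoff sums of step functions over a random circle rotation, by Kesten's theorem \cite{Ke}.

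\subsection{Rational angles}

The index in \eqref{direction} makes sense for every $\alpha$. Theorem \ref{main} is contained in the following result.

\begin{thm}\label{uniform}
For every compact interval $I\subset(0,\pi/2)$ there exist $c,C>0$ such that \eqref{upper} and \eqref{lower} hold for all $\alpha\in I$ and all $t\geq C$.
\end{thm}

If $\alpha\in I$ is a rational multiple of $\pi$ with large denominator $m$, the relevant quantity is $n_t$ modulo $m$. By time $e^{Cm}$ a definite proportion of the orbits have taken every residue. Up to time $e^{\eps m}$, with $\eps$ small, most orbits spend most of their time in a small proportion of the residues. A time scale exponential in $m$ was also observed in \cite{WCP}.

\subsection{Outline of the proof}

We prove Theorem \ref{uniform} for rational angles, with constants independent of the denominator, and pass to the limit.

Unfolding the triangle, and identifying directions that differ by $\pi$, gives a flat surface which is conformally the plane. The index is essentially the height in this plane. Deforming the flat structure along its Teichm\"uller disc and uniformizing again, we get a family $F_z$ of homeomorphisms of the plane, holomorphic in $z$. For $z$ near the unit circle, $F_z$ is almost constant along the orbits in the direction determined by $\arg z$.

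An orbit of length $t$ usually stays polynomially far from the acute vertices, hence within a vertical strip of width $O(\log t)$. The area theorem and the mean value property then show that $F_z$ changes relative heights by $O(\log t)$. This gives \eqref{upper}.

For \eqref{lower} we compare two harmonic functions of $z$. The first is the logarithm of the derivative of $F_z$ at a point. It is typically large, so it must also take very negative values, and this forces many cylinders of periodic orbits. The second is $\log|F_z(x)-F_z(x')|$, which is very negative near the direction of each cylinder containing $x$ and $x'$. Its mean value limits the total weight of the cylinders through a given pair of points. So most cylinders must be spread over a range of order $\log t$, and a definite proportion of the orbits follow one of them for a full period.

Averaging over circles in a Teichm\"uller disc goes back to Kontsevich \cite{Ko} and Forni \cite{F}. That long cylinders can carry the growth of such an average is the mechanism behind the Siegel--Veech term in the formula of Eskin, Kontsevich and Zorich \cite{EKZ}; see \cite{AEZ} for genus zero. The relation between rational right triangles and genus zero strata is studied in \cite{Ap}. In those works the topology is fixed, whereas here it is essential that no constant depends on it.

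\begin{rem}
We do not obtain a limit law, and the exponent $1/3$ is not claimed to be optimal. The estimate \eqref{upper} concerns each fixed time. It does not exclude brief excursions to larger values of the index, so it does not bound from above the total number of directions taken.
\end{rem}

\section{Classical distortion theorems}\label{classical}

We write $B(u,s)$ for the open disc of center $u$ and radius $s$, and $x^\pm=\max(\pm x,0)$. The modulus of a flat annulus is its height divided by its circumference. In this section $C$ is an absolute constant.

\begin{thm}[Koebe, see \cite{P}]\label{koebe}
Let $f$ be univalent on $B(0,s)$. Its image contains $B(f(0),s|f'(0)|/4)$, and $|f(u)-f(0)|\leq2s|f'(0)|$ for $|u|\leq s/2$. If $f$ is univalent on a half-plane, then $\log|f'|$ is $C$-Lipschitz for the hyperbolic metric.
\end{thm}

The next statement follows from Cartwright's growth theorem \cite[Chapter 2]{H}, which bounds a two-valent function in terms of its first Taylor coefficients, and from Cauchy's inequalities.

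\begin{thm}\label{cartwright}
If $f$ is holomorphic on $B(0,s)$ and takes each value at most twice, then
$$\max_{|u|\leq s/2}|f(u)-f(0)|\leq C\max_{|u|\leq s/16}|f(u)-f(0)|.$$
\end{thm}

\begin{thm}[Teichm\"uller, see {\cite[Chapter III]{A}}]\label{teich}
If an annulus of modulus $M$ in $\C$ separates $\{p_0,p_1\}$ from $\{p_2,\infty\}$, then
$$e^{2\pi M}\leq16\Big(1+\frac{|p_2-p_0|}{|p_1-p_0|}\Big).$$
\end{thm}

\begin{thm}[Ahlfors--Bers \cite{AB}]\label{ab}
Let $\beta$ be measurable on $\C$ with $|\beta|\leq1$. For $|z|<1$ there is a unique quasiconformal homeomorphism of the sphere which fixes $0,1,\infty$ and has Beltrami coefficient $z\beta$. Its value at a point is holomorphic in $z$ and jointly continuous in $z$ and the point.
\end{thm}

\section{The planar model}

Until Section \ref{end} we assume that $\alpha\in I$ and that $a=\alpha/\pi$ is rational. Put $b=\frac12-a$ and $\gamma=\min(a,b)$. The positive constants $c$ and $C$ depend only on $I$ and may change from line to line.

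\subsection{Unfolding}

Consider on $\C$ the quadratic differential
$$q=\kappa\,\frac{e^{2a\zeta}}{1-e^\zeta}\,d\zeta^2 .$$
By the Schwarz--Christoffel formula in the variable $e^\zeta$, for a suitable $\kappa>0$ a primitive of $\sqrt q$ maps the strip $0<\Im\zeta<\pi$ onto $P_\alpha$. The pole $0$ goes to the right angle, the line $\Im\zeta=\pi$ to the hypotenuse, and the two ends to the acute vertices.

Let $S$ be the plane with the flat metric $|q|$, and let $\nu$ be its area. Reflections in the lines $\Im\zeta\in\pi\Z$ are isometries. Thus $S$ is tiled by copies of $P_\alpha$, and its geodesics are unfolded billiard orbits. The completion of $S$ has two more points, $\Re\zeta=\pm\infty$, which we call the \emph{acute vertices}. A \emph{vertex} is an acute vertex or a pole of $q$.

The \emph{cells} $Q_j=\{(2j-1)\pi\leq\Im\zeta<(2j+1)\pi\}$ have area $1$. We put $n(\zeta)=j$ on $Q_j$.

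The translation $\zeta\mapsto\zeta+2\pi i$ multiplies $q$ by $\omega^{-1}$, where $\omega=e^{-4\pi ia}$. Let $\Omega$ be the quotient of the unit tangent bundle of $S$ by this translation. The geodesic flow preserves the Liouville probability $\P$ on $\Omega$. We represent an element of $\Omega$ by a vector $v$ based at $x\in Q_0$, and denote its geodesic by $x_s$. The \emph{direction} $\sigma=q(v)$ is uniform on the unit circle and independent of $x$, and it is constant along the geodesic in $S$. By construction,
\begin{equation}\label{law}
|n(x_s)|\text{ under }\P\text{ has the law of }|n_s|\text{ under }\mu .
\end{equation}

We will also use the double cover $\widehat S\to S$ branched at the poles. It is a translation surface without cone points, on which the covering involution acts as a half turn.

\begin{lemma}\label{elementary}
\begin{enumerate}
\item Along a geodesic segment of length $s$ in $S$ or $\widehat S$, the function $n$ varies by at most $C(s+1)$. Closed geodesics have length at least $c$.
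\item The probability that $x_s$ comes within $\eps$ of a vertex for some $|s|\leq t$ is at most $C\eps(t+1)$.
\item Points with $|\Re\zeta|\geq X\geq1$ are within $Ce^{-\gamma X}$ of an acute vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
A short piece of billiard orbit meets at most two sides, so it is an orbit in a wedge and has a bounded number of reflections. This gives (1); geodesics of $\widehat S$ through a pole are limits of parallel ones. An orbit as in (2) is within $2\eps$ of a vertex at one of $O(t/\eps+1)$ fixed times, and each of these events has probability $O(\eps^2)$. Finally (3) follows by integrating $|q|^{1/2}$ along a horizontal ray.
\end{proof}

\subsection{Affine deformations and cylinders}

Let $\xi=\int\sqrt q$ denote local flat coordinates. For $|z|<1$, the coordinates $\xi-z\bar\xi$ define a new flat surface $S_z$ with the same geodesics. If $z=r\sigma$ with $|\sigma|=1$, lengths are multiplied by $1-r$ in the direction $\sigma$ and by $1+r$ in the perpendicular direction. Areas are multiplied by $1-r^2$.

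A \emph{cylinder} $Z$ is a maximal open annulus of $S$ filled by parallel closed geodesics avoiding the poles. Its boundary contains a vertex. Let $l(Z)$ be its circumference, $h(Z)$ its height, $\sigma_Z$ its direction, and $\lambda(Z)=h(Z)/l(Z)$. Every point of $S$ is at bounded distance from a vertex, so $h\leq C$, $l\geq c$ and $\lambda\leq C$. The closed geodesics of $Z$ are Jordan curves in the plane, so $Z$ has an inner and an outer side. The translations by $2\pi i\Z$ act freely on the set of cylinders.

For $z=r\sigma$, the modulus of $Z$ in $S_z$ is a multiple of the Poisson kernel:
\begin{equation}\label{poisson}
M_Z(z)=\lambda(Z)\,\frac{1-r^2}{(1-r)^2+r|\sigma-\sigma_Z|^2}.
\end{equation}
Let $M(x,z)$ be the supremum of $M_Z(z)$ over the cylinders containing $x$, or $0$ if there are none. We write $\P_\sigma$ and $\E_\sigma$ for averages over $\sigma$ alone, with $z=r\sigma$.

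\begin{lemma}\label{moduli}
Fix $x\in S$ and $\frac12\leq r<1$.
\begin{enumerate}
\item For each $z$, at most one cylinder through $x$ has $M_Z(z)>1$.
\item $\P_\sigma(M(x,z)>R)\leq CR^{-1/2}$ for $R\geq1$.
\item $\E_\sigma M_Z=\lambda(Z)$ and $M_Z\leq2\lambda(Z)/(1-r)$. If $\lambda(Z)\geq100(1-r)$, then $\E_\sigma(M_Z\mathbf 1_{M_Z\geq8})\geq\lambda(Z)/7$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two cylinders through $x$ are transverse. In $S_z$ the circumference of each is at least the height of the other, so the product of their moduli is at most $1$. This is (1).

Let $R\geq4$. By \eqref{poisson}, if the arc $\{M_Z>R\}$ is non-empty, then its measure is at most $C\sqrt{\lambda(1-r)/R}$, while $\{M_Z>1\}$ has measure at least $c\sqrt{\lambda(1-r)}$. The latter arcs are disjoint, and (2) follows.

The first two claims of (3) are immediate. For the last one, use the arc $|\sigma-\sigma_Z|\leq1-r$. It has measure at least $(1-r)/\pi$, and on it $M_Z\geq\lambda/(2(1-r))$.
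\end{proof}

\section{The distortion estimate}

Fix $r<1$ such that $T=\log\frac1{1-r}$ is at least $1$. From now on $z=r\sigma$ whenever we take a probability or an expectation. If a function of $z$ is harmonic near the disc $|z|\leq r$, then $\E_\sigma$ gives its value at $0$.

\subsection{Uniformization}

Choose an integer $m\geq1$ with $am\in\Z$. The conformal structure of $S_z$ has Beltrami coefficient $-z\bar q/|q|$, which has period $2\pi im$. Applying Theorem \ref{ab} in the variable $e^{\zeta/m}$ and lifting, we get conformal isomorphisms
$$F_z:S_z\to\C,\qquad F_z(\zeta+2\pi im)=F_z(\zeta)+2\pi im,$$
with $F_0=\mathrm{id}$ and $z\mapsto F_z(\zeta)$ holomorphic. The displayed properties determine $F_z$ up to an additive constant. Hence, for some $k(z)$,
\begin{equation}\label{equiv}
F_z(\zeta+2\pi i)=F_{\omega z}(\zeta)+k(z).
\end{equation}

Let $\phi_z(x)$ be the norm of the derivative of $F_z$ at a regular point $x$, for the metric of $S_z$. Take $\xi$ centered at $x$. Then $\phi_z(x)$ is the absolute value of
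$$\frac1{2\pi i}\oint\frac{F_z\,d(\xi-z\bar\xi)}{(\xi-z\bar\xi)^2},$$
the integral being over a fixed small circle around $x$. This is holomorphic in $z$ and does not vanish. So \emph{$\log\phi_z(x)$ is harmonic in $z$.}

\subsection{The two ends}

On a left half-plane we may take $\xi=\frac{\sqrt\kappa}a e^{a\eta}$, where $\eta=\zeta+O(e^{\Re\zeta})$ is univalent and commutes with $\zeta\mapsto\zeta+2\pi i$. Put
$$\eta^-_z=\eta+\frac1a\log\big(1-z\bar\xi/\xi\big),\qquad\text{so that}\qquad \xi-z\bar\xi=\frac{\sqrt\kappa}a e^{a\eta_z^-}.$$
This is an injective holomorphic chart of $S_z$, since $\eta\mapsto\eta^-_z$ lifts an invertible linear map. It depends holomorphically on $z$. The same construction, with $-b$ in place of $a$, gives a chart $\eta_z^+$ on a right half-plane. There is a constant $C_0$ such that both charts are defined for $\pm\Re\zeta\geq C_0$ and
$$|\eta_z^\pm(\zeta)-\zeta|\leq C_0T\qquad\text{for }|z|<(1+r)/2 .$$

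Fix a constant $A\geq\max(20,10C_0,4/\gamma)$, depending only on $I$, and set
$$L=AT,\qquad K=\{|\Re\zeta|\leq L/2\},\qquad H^\pm=\{\pm\Re w>L\}.$$
By Lemma \ref{elementary}(3), the complement of $K$ lies within $Ce^{-2T}$ of the acute vertices.

For $w\in H^\pm$, the image under $\eta_z^\pm$ of the circle $|\zeta-w|=L/2$ winds once around $w$. So the maps
$$g^\pm_z=F_z\circ(\eta_z^\pm)^{-1}:H^\pm\to\C$$
are defined and univalent, and the sets $g_z^-(H^-)$, $g_z^+(H^+)$, $F_z(K)$ are pairwise disjoint. Cauchy's formula
$$g_z^\pm(w)=\frac1{2\pi i}\oint_{|\zeta-w|=L/2}\frac{F_z(\zeta)\,d\eta_z^\pm(\zeta)}{\eta_z^\pm(\zeta)-w}$$
shows that $g_z^\pm(w)$ is holomorphic in $z$ for $|z|<(1+r)/2$. Moreover $g_z^\pm$ satisfies \eqref{equiv} with the same $k(z)$.

\begin{lemma}\label{area}
We have
$$\E_\sigma\Big(\Area F_z(K\cap Q_0)+\sum_\pm\int_{H^\pm\cap Q_0}|(g_z^\pm)'-1|^2\Big)\leq4\pi L .$$
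\end{lemma}

\begin{proof}
We work in $\C/2\pi im\Z$. There $g_z^\pm$ is a univalent map of a neighborhood of a puncture, so
$$g_z^\pm(w)=w+c_\pm(z)+\sum_{j\geq1}b_j^\pm(z)e^{\mp jw/m}.$$
The functions $c_\pm$ are holomorphic and vanish at $0$.

The region between the images of the circles $\Re w=\pm X$ has area $2\pi m(2X+\Re(c_+-c_-))+o(1)$ as $X\to\infty$. It contains $F_z(K)$ and the images of the two annuli $L<\pm\Re w<X$. The function $(g_z^\pm)'-1$ has mean zero on vertical circles, so each of these two images has area $2\pi m(X-L)+\int|(g_z^\pm)'-1|^2$, the integral being over the annulus. Letting $X\to\infty$,
$$\Area F_z(K)+\sum_\pm\int_{H^\pm}|(g_z^\pm)'-1|^2\leq2\pi m\big(2L+\Re(c_+-c_-)\big).$$
The average of the right side is $4\pi mL$. By \eqref{equiv}, the $m$ cells contribute equally to the average of the left side.
\end{proof}

For $\ell\geq2L$, let $\delta_\ell^\pm(z)$ be the root mean square of $(g_z^\pm)'-1$ on the disc $B(\pm\ell,\ell-L)$. This disc meets at most $C\ell$ cells, so
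\begin{equation}\label{delta}
\E_\sigma(\delta_\ell^\pm)^2\leq CL/\ell .
\end{equation}
By subharmonicity, $|(g_z^\pm)'-1|$ is at most $\delta_\ell^\pm$ at the center, and at most $2\delta_\ell^\pm$ on the concentric disc of half the radius. Below we write $g_z=g_z^-$.

\subsection{Positions of points}

\begin{lemma}\label{position}
Let $\ell\geq2L$ and let $x\in K$ satisfy $|n(x)|\leq L$. Put
$$\psi(z)=\log\frac{|F_z(x)-g_z(-\ell)|}{(\ell-L)\,|g_z'(-\ell)|}.$$
Then $\E_\sigma\psi^+\leq C(L/\ell)^{1/3}$.
\end{lemma}

\begin{proof}
Write $\delta=\delta^-_\ell(z)$ and $s=\ell-L$. We claim that
\begin{equation}\label{psi}
\psi\geq-C\delta^{2/3}.
\end{equation}
The point $F_z(x)$ is omitted by $g_z$, so $\psi\geq-\log4$ by Theorem \ref{koebe}. We may thus assume $0<\delta\leq1/100$, the case $\delta=0$ being immediate.

Expand $g_z'(-\ell+u)-1=\sum_{j\geq0}\beta_j(u/s)^j$, so that $\delta^2=\sum|\beta_j|^2/(j+1)$. Let $\eps=\delta^{2/3}$. For $|u|=(1-\eps)s$, the Cauchy--Schwarz inequality gives
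$$|g_z(-\ell+u)-g_z(-\ell)-u|\leq s\delta\sqrt{\log(1/\eps)}\leq s\delta\eps^{-1/2}=s\eps .$$
By Rouch\'e's theorem, the image of $g_z$ contains $B(g_z(-\ell),(1-2\eps)s)$. Since $|g_z'(-\ell)|\leq1+\delta$, we get \eqref{psi}.

Now $\psi$ is harmonic in $z$. We have $|x|\leq CL$ and $g_0(w)=w+O(e^{\Re w})$, so $\psi(0)\leq CL/\ell$. Therefore
$$\E_\sigma\psi^+=\psi(0)+\E_\sigma\psi^-\leq CL/\ell+C\,\E_\sigma\delta^{2/3},$$
and we conclude by \eqref{delta}.
\end{proof}

For distinct $x,x'\in K$, define
$$D(x,x',z)=\log\frac{L+|F_z(x)-g_z(-2L)|+|F_z(x')-g_z(-2L)|}{|F_z(x)-F_z(x')|}\geq0 .$$

\begin{lemma}\label{pairs}
For $1\leq N\leq L$,
$$\int_{K\cap Q_0}\int_{K\cap\{|n|\leq N\}}\E_\sigma D(x,x',z)\,d\nu(x')\,d\nu(x)\leq CN\log\frac{eL}N .$$
\end{lemma}

\begin{proof}
By Lemma \ref{position} with $\ell=2L$ and by \eqref{delta}, the logarithm of the numerator has average at most $\log L+C$. The logarithm of the denominator is harmonic in $z$. Hence
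$$\E_\sigma D\leq C+\log\frac L{|x-x'|},$$
where $|x-x'|$ is the Euclidean distance in the $\zeta$-plane. The density of $\nu$ is bounded except for simple poles, so $\int\log^+(1/|x-x'|)\,d\nu(x')\leq C$. Thus the cell $Q_j$ contributes at most $C+\log(L/(1+|j|))$. It remains to sum over $|j|\leq N$.
\end{proof}

\section{The confinement estimate}

\begin{prop}\label{confine}
For $t\geq C$, $0\leq s\leq t$ and $R\geq1$,
$$\P(|n(x_s)|>R\log t)\leq CR^{-1/3}.$$
\end{prop}

\begin{proof}
Take $1-r=t^{-4}$ and $\ell=\frac15R\log t$, so that $L/\ell=20A/R$. We may assume $\ell\geq2L$. By Lemma \ref{elementary}(1) we may also assume $R\leq Ct$. We remove three events of probability at most $CR^{-1/3}$.

\emph{The map $F_z$ is almost constant along the orbit.} Recall that $z=r\sigma$, where $\sigma$ is the direction of the orbit. The speed of $u\mapsto F_z(x_u)$ is $(1-r)\phi_z(x_u)$, while the Jacobian of $F_z$ with respect to $\nu$ is $(1-r^2)\phi_z^2$. By \eqref{equiv}, $\phi_{r\sigma}(x)$ is a well defined function on $\Omega$. Invariance of $\P$, the Cauchy--Schwarz inequality and Lemma \ref{area} give
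$$\E\int_0^t\mathbf 1_K(x_u)\Big|\frac d{du}F_z(x_u)\Big|\,du\leq t\sqrt{4\pi L(1-r)}=\frac{\sqrt{4\pi L}}t .$$
By Lemma \ref{elementary}(2), the orbit leaves $K$ before time $t$ with probability at most $C/t$. So, outside an event of probability $C/t$, it stays in $K$ and
\begin{equation}\label{e1}
|F_z(x_s)-F_z(x_0)|\leq L .
\end{equation}

\emph{Both endpoints are mapped near their reference points.} If $\psi\leq1$ and $\delta^-_\ell\leq1$ in Lemma \ref{position}, then $|F_z(x)-g_z(-\ell)|\leq6\ell$. The quantity $|F_z(x)-g_z(-\ell+2\pi i\,n(x))|$ is again a function on $\Omega$. So, outside a further event of probability $C(L/\ell)^{1/3}$,
\begin{equation}\label{e2}
|F_z(x_u)-g_z(-\ell+2\pi i\,n(x_u))|\leq6\ell\qquad\text{for }u=0\text{ and }u=s .
\end{equation}

\emph{The reference points are separated.} Let
$$d(\sigma)=|g_z(-\ell+2\pi i)-g_z(-\ell)-2\pi i|.$$
Then $d\leq4\pi\delta_\ell^-$, so $\E_\sigma d\leq C(L/\ell)^{1/2}$. By \eqref{equiv}, $|g_z(-\ell+2\pi ij)-g_z(-\ell)-2\pi ij|$ is bounded by a Birkhoff sum of $d$ of length $|j|$, for the rotation $\sigma\mapsto\omega^{\pm1}\sigma$. The maximal ergodic inequality shows that, outside an event of probability $C(L/\ell)^{1/2}$,
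\begin{equation}\label{e3}
|g_z(-\ell+2\pi ij)-g_z(-\ell)|\geq\pi|j|\qquad\text{for all }j\in\Z .
\end{equation}

Together, \eqref{e1}, \eqref{e2} and \eqref{e3} give $\pi|n(x_s)|\leq13\ell$. Hence $|n(x_s)|\leq R\log t$.
\end{proof}

\section{The spreading estimate}

\subsection{Small derivatives and cylinders}

Fix a closed disc $\Delta$ in the interior of $Q_0$, disjoint from the poles and independent of $\alpha$. We discard the points of $\Delta$ which lie on a geodesic segment joining two poles; they form a null set.

Let $x\in\Delta$ and $|z|=r$, and let $\rho$ be the distance in $S_z$ from $x$ to the acute vertices. It is realized by a segment, since the quotient of $S_z$ by $2\pi im\Z$ has compact completion. Give $\widehat S$ the metric lifted from $S_z$. Its exponential map at a lift of $x$ is a local isometry $\hat e:B(0,\rho)\to\widehat S$. Let $e$ be its projection to $S$, and let
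$$f=F_z\circ e .$$
Then $f$ is holomorphic on $B(0,\rho)$ and $|f'(0)|=\phi_z(x)$.

Suppose $f(u_1)=f(u_2)$ with $u_1\neq u_2$. There are two possibilities.
\begin{itemize}
\item If $\hat e(u_1)=\hat e(u_2)$, then $\tau=u_2-u_1$ is a \emph{period}: we have $\hat e(u+\tau)=\hat e(u)$ whenever both sides are defined.
\item Otherwise the two points are exchanged by the involution, and $e$ maps the midpoint of $u_1$ and $u_2$ to a pole.
\end{itemize}

\begin{lemma}\label{period}
If there is a period $\tau$ with $|\tau|\leq\rho$, then $M(x,z)\geq\rho/(2|\tau|)$.
\end{lemma}

\begin{proof}
Rotate the disc so that $\tau>0$. Then $\hat e$ and $f$ extend periodically to a neighborhood of the strip $|\Im u|\leq\rho/2$. Call a horizontal line in this strip \emph{singular} if it contains a point $u_0$ mapped to a pole. Near such a line, $f(2u_0-u)=f(u)$.

There is at most one singular line. Indeed, if there were two, $|f|$ would attain its maximum on the closed strip between them, and by symmetry this would be a local maximum.

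The real axis is not singular, by our choice of $x$. So one of the two strips $0\leq\pm\Im u\leq\rho/2$ contains no singular line. Its horizontal lines project to closed geodesics of $S_z$ of length at most $\tau$. They lie in a cylinder through $x$ of height at least $\rho/2$.
\end{proof}

\begin{lemma}\label{derivative}
If $T\geq C$, there is a function $W(z)\geq0$ with $\E_\sigma W\leq C$ such that for $x\in\Delta$ and $|z|=r$,
$$-\log\phi_z(x)\leq C\big(T+M(x,z)\big)+W(z).$$
\end{lemma}

\begin{proof}
Let $W=\sum_\pm\big(\log|(g_z^\pm)'(\pm2L)|\big)^-$. Each logarithm is harmonic in $z$ and bounded at $0$, and its positive part has bounded average by \eqref{delta}. So $\E_\sigma W\leq C$.

Lengths in $S_z$ lie between $e^{-T}$ and $2$ times lengths in $S$. Hence $ce^{-T}\leq\rho\leq C$, the map $f$ is univalent on $B(0,ce^{-T})$, and all periods have length at least $ce^{-T}$. Let $p$ be the infimum of $\rho$ and of the lengths of the periods. By Lemma \ref{period},
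$$\rho/p\leq2+4M(x,z).$$

Put $s(u)=\min(p/2,\rho-|u|)$. Among three points with the same image under $f$, two differ by a period. So $f$ takes each value at most twice on $B(u,s(u))$. Define
$$\osc(u)=\max\{|f(u')-f(u)|:|u'-u|\leq s(u)/16\}.$$
Theorem \ref{cartwright} gives
\begin{equation}\label{step}
\osc(u')\leq C\osc(u)\qquad\text{whenever }|u'-u|\leq s(u)/4 .
\end{equation}
Applying the same theorem to $O(T)$ discs centered at $0$, and then Theorem \ref{koebe}, we also get
\begin{equation}\label{start}
\osc(0)\leq e^{CT}\phi_z(x).
\end{equation}

Take a radius of $B(0,\rho)$ whose image tends to an acute vertex. We treat the left vertex, the right one being analogous. Let $u_*$ be the last point of this radius at which $w_*=\eta_z^-(e(u_*))$ has real part $-2L$. Then
$$\rho-|u_*|=\frac{\sqrt\kappa}a e^{-2aL},$$
which is less than $p/2$ for large $T$. So this number equals $s(u_*)$, and $|f'(u_*)|=|g_z'(w_*)|/(a\,s(u_*))$. By Cauchy's inequality, $\osc(u_*)\geq c|g_z'(w_*)|$.

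The radius has length at most $Ce^T$ in $S$, so $|\Im w_*|\leq Ce^T$ by Lemma \ref{elementary}(1). Thus $w_*$ is at hyperbolic distance at most $CT$ from $-2L$ in $H^-$. By Theorem \ref{koebe},
\begin{equation}\label{finish}
\osc(u_*)\geq e^{-CT-W}.
\end{equation}
We can go from $0$ to $u_*$ in at most $C(\rho/p+T)$ steps of the kind allowed in \eqref{step}. Combining this with \eqref{start} and \eqref{finish} proves the lemma.
\end{proof}

\subsection{Localization is impossible}

\begin{prop}\label{spread}
There is $\eps>0$, depending only on $I$, such that for $t\geq C$,
$$\sup_{0\leq s\leq t/2}\P(|n(x_s)|>\eps\log t)>\eps .$$
\end{prop}

\begin{proof}
Suppose instead that
\begin{equation}\label{loc}
\P(|n(x_s)|>\eps\log t)\leq\eps\qquad\text{for }|s|\leq t/2 ;
\end{equation}
negative times are covered by reversing $v$. We will reach a contradiction when $\eps$ is small and $t$ is large in terms of $\eps$. The constants $c,C$ below are independent of $\eps$ and of the other small parameters.

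Take $1-r=t^{-1/2}$, so that $T=\frac12\log t$, and put $N=2\eps\log t$. Call two points \emph{near} if their values of $n$ differ by at most $N$. Lemma \ref{pairs} becomes
\begin{equation}\label{budget}
\iint_{\substack{x\in K\cap Q_0,\ x'\in K\\ x'\text{ near }x}}\E_\sigma D\,d\nu\,d\nu\leq C\eps\log(1/\eps)\,T .
\end{equation}
Let $\P_\Delta$ and $\E_\Delta$ denote conditioning on $x\in\Delta$.

\medskip
\noindent\emph{Step 1. The derivative is usually large.} We show that, given $\eps_0>0$, for small $\eps$ and large $t$ we have
\begin{equation}\label{large}
\P_\Delta(\log\phi_z(x)<T/4)\leq\eps_0 .
\end{equation}
Let $0<\delta<1/16$, let $\rho_0=e^{-T/2}$, and let $U=B(0,\delta\rho_0/2)$. We remove three events.

The first is that some vertex is at distance less than $\delta^{1/2}\rho_0$ from $x$ in $S_z$. In that case the orbit $x_s$ comes within $\delta^{1/2}e^{-T/2}$ of a vertex in $S$, at some time $|s|\leq\delta^{1/2}e^{T/2}$. By Lemma \ref{elementary}(2), this has probability at most $C\delta$ for large $t$.

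The second is that $M(x,z)\geq\delta^{-1/2}/4$. By Lemma \ref{moduli}(2), it has probability at most $C\delta^{1/4}$.

Outside these two events, $e$ maps no point of $B(0,\delta\rho_0)$ to a pole, and by Lemma \ref{period} no period is shorter than $2\delta\rho_0$. So $f$ is univalent on $B(0,\delta\rho_0)$. Moreover $\nu(e(U))\geq\delta^2/4$, and $e(U)\subset K$ for large $t$.

The third event is that the first two fail and more than half of $e(U)$ is not near $x$. A point $e(u)$ with $u\in U$ is reached from $x_s$ by a perpendicular segment of length at most $1$ in $S$. Here $|s|\leq e^{T/2}$, and $s$ depends only on the coordinate of $u$ along $v$. So $|n(e(u))|\leq|n(x_s)|+C$. By \eqref{loc}, Fubini's theorem and Markov's inequality, the third event has probability at most $C\eps$.

Suppose that none of the three events occurs and that $\log\phi_z(x)<T/4$. By Theorem \ref{koebe}, $|F_z(x')-F_z(x)|\leq e^{-T/4}$ for $x'\in e(U)$. So $D(x,x',z)\geq T/4$ on a set of points near $x$ of area at least $\delta^2/8$. By \eqref{budget}, this happens with probability at most $C\delta^{-2}\eps\log(1/\eps)$. Choosing first $\delta$ and then $\eps$, we get \eqref{large}.

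\medskip
\noindent\emph{Step 2. There are many cylinders.} Since $\log\phi_z(x)$ is harmonic in $z$ and $\phi_0$ is bounded on $\Delta$, we have $\E_\Delta\log\phi_z(x)\leq C$. Using Lemma \ref{derivative} on the exceptional event of \eqref{large},
$$C\geq(1-\eps_0)T/4-C\eps_0T-C\,\E_\Delta M(x,z)-C .$$
Fix $\eps_0$ small enough, depending only on $I$. Then $\E_\Delta M(x,z)\geq cT$.

Let $\mathcal Z$ be the set of cylinders with $\lambda(Z)\geq100(1-r)$, taken modulo translation by $2\pi i\Z$. By Lemma \ref{moduli}(3), all other cylinders have $M_Z\leq200$. So $\E_\sigma M(x,z)$ is at most $200$ plus the sum of $\lambda(Z)$ over the cylinders through $x$ which represent elements of $\mathcal Z$. Integrating over $x\in Q_0$, we get
\begin{equation}\label{many}
\sum_{Z\in\mathcal Z}\lambda(Z)\nu(Z)\geq c_1T,
\end{equation}
where $c_1>0$ depends only on $I$.

\medskip
\noindent\emph{Step 3. Most of them are neither small nor spread.} For $Z\in\mathcal Z$ we have $c\leq l(Z)\leq C\sqrt t$. Split $\mathcal Z$ into at most $CT$ classes
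$$\mathcal Z_j=\{Z\in\mathcal Z:2^j\leq l(Z)<2^{j+1}\}.$$
Fix a constant $c_2\leq1/100$ such that $c_2\lambda(Z)\leq1/100$ for every cylinder. Let $E_Z$ be the set of unit vectors based at distance at least $h(Z)/4$ from $\partial Z$ in $Z$, making an angle at most $c_2\lambda(Z)$ with its closed geodesics. The Liouville measure of $E_Z$ is a fixed multiple of $\lambda(Z)\nu(Z)$. An orbit starting in $E_Z$ stays in $Z$ for time $4l(Z)$, during which it goes all the way around.

Within one class the sets $E_Z$ are disjoint, and this includes different translates of one cylinder. Indeed, suppose $E_Z$ meets $E_{Z'}$, with $\lambda(Z')\leq\lambda(Z)$. The closed geodesic of $Z'$ through the base point has length less than $2l(Z)$ and makes an angle at most $2c_2\lambda(Z)$ with those of $Z$. So it stays in $Z$, which forces $Z=Z'$. The sets $E_Z$, $Z\in\mathcal Z_j$, therefore embed disjointly in $\Omega$.

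Given $\delta_1>0$, call $Z$ \emph{small} if $\nu(Z)\leq\delta_1$. If $Z\in\mathcal Z_j$ is small, every orbit starting in $E_Z$ comes within $h(Z)\leq\delta_12^{-j}$ of a vertex before time $2^{j+2}$. By Lemma \ref{elementary}(2),
$$\sum_{Z\in\mathcal Z_j\text{ small}}\lambda(Z)\nu(Z)\leq C\delta_1 .$$

Call $Z$ \emph{spread} if more than $1/8$ of the pairs in $Z\times Z$, for $\nu\otimes\nu$, are not near. Since $h(Z)\leq C$, the value of $n$ at a point of $Z$ is determined up to $C$ by its coordinate along the closed geodesics. Choose a vector uniformly in $E_Z$ and a time $s$ uniformly in $[0,2^{j+2}]$. The coordinates of $x_0$ and $x_s$ have a joint density at least $1/4$ of the uniform one. So, if $Z$ is spread, then
$$|n(x_s)-n(x_0)|>N-C>\eps\log t$$
with probability at least $1/32$. Since $2^{j+2}\leq t/2$ for large $t$, \eqref{loc} gives
$$\sum_{Z\in\mathcal Z_j\text{ spread}}\lambda(Z)\nu(Z)\leq C\eps .$$

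Let $\mathcal G$ be the set of $Z\in\mathcal Z$ which are neither small nor spread. Fix $\delta_1$ small, depending only on $I$, and take $\eps$ small. Summing over the classes and using \eqref{many},
\begin{equation}\label{good}
\sum_{Z\in\mathcal G}\lambda(Z)\nu(Z)^2\geq\delta_1c_1T/2 .
\end{equation}

\medskip
\noindent\emph{Step 4. The contradiction.} Let $Z$ represent an element of $\mathcal G$, and cut it into four annuli of equal height, numbered from the inside. The first two form its \emph{inner half}. The third is at distance at least $h(Z)/4\geq ce^{-T}$ from the acute vertices. So for large $t$ it lies in the strip $K$, together with everything it encloses.

Let $x\neq x'$ belong to the inner half. The image of the third annulus under $F_z$ has modulus $M_Z(z)/4$. It is disjoint from the connected unbounded set $g_z(H^-)$, so it separates $\{F_z(x),F_z(x')\}$ from $\{g_z(-2L),\infty\}$. By Theorem \ref{teich},
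$$D(x,x',z)\geq\frac\pi2M_Z(z)-\log32 ,$$
and this is at least $M_Z(z)$ when $M_Z(z)\geq8$. By parts (1) and (3) of Lemma \ref{moduli},
$$\E_\sigma D(x,x',z)\geq\frac17\sum_Z\lambda(Z),$$
where the sum is over all such cylinders whose inner half contains $x$ and $x'$.

The pairs in the inner half have measure $\nu(Z)^2/4$. As $Z$ is not spread, those which are near have measure at least $\nu(Z)^2/8$. Hence the left side of \eqref{budget} is at least
$$\frac1{56}\sum_{Z\in\mathcal G}\lambda(Z)\nu(Z)^2 .$$
For small $\eps$, this contradicts \eqref{good}.
\end{proof}

\section{From the model to the billiard flow}\label{end}

\begin{proof}[Proof of Theorem \ref{uniform}]
Assume first that $\alpha/\pi$ is rational. By \eqref{law}, Proposition \ref{confine} is \eqref{upper}.

Let $\eps$ be given by Proposition \ref{spread}, and put $\Phi(u)=\P(|n(x_u)|>\frac\eps2\log t)$. By invariance of $\P$, the increment $n(x_{s+u})-n(x_s)$ has the law of $n(x_u)$. So
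$$\P(|n(x_s)|>\eps\log t)\leq\Phi(s+u)+\Phi(u).$$
Take $s\leq t/2$ for which the left side exceeds $\eps$, and average over $u\in[0,t/2]$. We obtain $\frac1t\int_0^t\Phi\geq\eps/4$, which gives \eqref{lower}.

Now let $\alpha\in I$ be arbitrary. We may assume that $I$ has non-empty interior. Choose $\alpha_k\in I$ tending to $\alpha$ with $\alpha_k/\pi$ rational, and identify the triangles by affine maps tending to the identity. Fix $s$. Almost every orbit in $P_\alpha$ meets no vertex during $[0,s]$ and is in the interior at times $0$ and $s$. For large $k$, the corresponding orbit in $P_{\alpha_k}$ hits the same sequence of sides. Thus the law of $n_s$ converges in total variation. The constants do not depend on $k$, so \eqref{upper} and \eqref{lower} pass to the limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) follows by integrating the tail bound \eqref{upper} and using \eqref{lower}.

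For (2), take $R=C\eps^{-6}$ with $C$ large. By \eqref{upper}, the expected fraction of $[0,t]$ on which $|n_s|>R\log t$ is at most $\eps^2$. Apply Markov's inequality, and note that by \eqref{direction} each value of the index allows at most four directions.

For (3), \eqref{lower} gives $\max_{s\leq t}|n_s|>c\log t$ on a set of measure at least $c$. The index moves by unit steps. Since $\alpha/\pi$ is irrational, different values of the index give different directions, except for countably many $\theta_0$.
\end{proof}

\end{document}
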